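\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\title{Lipschitz $n$-connectedness for standard solvable Lie groups.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\rE}{\mathrm{E}}
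\newcommand{\rB}{\mathrm{B}}
\newcommand{\CE}{\mathrm{CE}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Kill}{Kill}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Rips}{Rips}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
To a standard solvable Lie group $G=U\rtimes A$ we attach a number $\nu(G)$, computed from the weights of $A$ on the homology groups $H_p(\fu;\fu^{\otimes q})$. We prove that $G$ is Lipschitz $n$-connected if and only if $\nu(G)\geq n+2$. The same inequality characterizes the groups with Euclidean isoperimetric inequalities up to dimension $n$, and the groups with $n$-connected asymptotic cones. For $n=1$, its sufficiency for Lipschitz connectedness is a theorem of Cohen. As a consequence, we determine the connectivity of the asymptotic cones of every connected Lie group and every polycyclic group.
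\end{abstract}

\section{Introduction.}

\paragraph{Lipschitz $n$-connectedness.} A simply connected solvable Lie group is contractible, so every sphere in it bounds a ball. Once the group has a left invariant Riemannian metric, we can ask how large this ball must be. There are two standard ways to say that it is no larger than in Euclidean space.

\begin{definition}
A metric space $X$ is Lipschitz $n$-connected if there is a constant $C$ such that, for $0\leq k\leq n$, every $L$-Lipschitz map $S^k\to X$ extends to a $CL$-Lipschitz map $D^{k+1}\to X$.

A complete Riemannian manifold has a Euclidean isoperimetric inequality in dimension $k$ if there is a constant $C$ such that every integral $k$-cycle of mass $v$ bounds an integral current of mass at most $Cv^{(k+1)/k}$.
\end{definition}

\paragraph{Standard solvable groups.} Let $G=U\rtimes A$, where $U$ is a simply connected nilpotent Lie group and $A\cong\RR^r$. The Lie algebra $\fu$ of $U$ is graded by $V=\Hom(A,\RR)$: the weight space $\fu_\alpha$ is the largest invariant subspace on which all eigenvalues of $\Ad(a)$ have modulus $e^{\alpha(a)}$ for each $a\in A$. Tensor powers and homology groups of $\fu$ inherit gradings. The weights of $\fu/[\fu,\fu]$ are called principal. Following Cornulier and Tessera \cite{ct}, we call $G$ standard solvable if $0$ is not a principal weight, and tame if $0$ is not in the convex hull of the principal weights.

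\paragraph{The theorems of Cornulier--Tessera and Cohen.} Write $\Kill(\fu)$ for the space of $\fu$-coinvariants in the symmetric square of $\fu$. Suppose that $G$ is standard solvable and that
\begin{equation}\label{eq:ct}
\text{no segment between principal weights contains $0$,}\qquad H_2(\fu)_0=\Kill(\fu)_0=0.
\end{equation}
Building on work of Abels \cite{ab} and Gromov \cite{gromov}, Cornulier and Tessera showed that $G$ has an at most quadratic Dehn function \cite[Theorem F]{ct}. Cohen \cite{cohen} then showed that $G$ is Lipschitz $1$-connected. In the other direction, the Dehn function is exponential if the segment condition fails or $H_2(\fu)_0\neq0$ \cite{ct}, and it is announced in \cite{ct} that it is superquadratic in many cases where $\Kill(\fu)_0\neq0$. For fundamental groups of asymptotic cones when the segment condition fails, see Burillo \cite{burillo} and Velut \cite{velut}.

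\paragraph{Higher dimensions.} Young \cite{young} proved that $\mathrm{Sol}_{2n+1}=\RR^{n+1}\rtimes\RR^n$ is Lipschitz $(n-1)$-connected, and deduced sharp bounds on its higher Dehn functions. Link \cite{link} and Leuzinger and Young \cite{ly} extended this to horospheres in products of Hadamard spaces and in symmetric spaces. These proofs use a nonpositively curved ambient space, which is not available for a general standard solvable group.

\paragraph{Main Theorem.} We will settle the question for all standard solvable groups and all $n$, in terms of the following invariant.

\begin{definition}
For $d\geq0$, let $\cW_d\subset V$ be the set of weights of
$$\bigoplus_{p+q=d}H_p(\fu;\fu^{\otimes q}),$$
where homology and tensor products are over $\RR$ and $\fu$ acts by the adjoint representation. Let $\nu(G)$ be the least value of $d_1+\dots+d_k$, with all $d_i\geq1$, for which there are $\alpha_i\in\cW_{d_i}$ whose convex hull contains $0$. If there are none, let $\nu(G)=\infty$.
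\end{definition}

The set $\cW_1$ consists of the principal weights. Hence $G$ is standard solvable exactly when $\nu(G)\geq2$. If $G$ is tame then $\nu(G)=\infty$, and otherwise $\nu(G)\leq r+1$ by Carath\'eodory's theorem. So $\nu(G)$ can be found by a finite computation.

\begin{theorem}\label{theorem:main}
Let $G$ be a standard solvable Lie group and let $n\geq1$. The following are equivalent.
\begin{enumerate}
\item $\nu(G)\geq n+2$.
\item $G$ is Lipschitz $n$-connected.
\item $G$ has Euclidean isoperimetric inequalities in dimensions $1,\dots,n$.
\item Every asymptotic cone of $G$ is $n$-connected and Lipschitz $n$-connected.
\item Some asymptotic cone of $G$ is $n$-connected.
\end{enumerate}
\end{theorem}

Since $\nu(G)\geq3$ implies \eqref{eq:ct}, the case $n=1$ says that Cohen's hypotheses are necessary as well as sufficient.

\paragraph{Arbitrary Lie groups.} Cornulier \cite{cor11} associates to each connected Lie group $\Gamma$ a group $U\rtimes H$ with bilipschitz equivalent asymptotic cones. Here $H$ is simply connected nilpotent, $U$ is the exponential radical, and $H$ acts diagonalizably on $\fu$. The group $U\rtimes(H/[H,H])$ is standard solvable, and we let $\nu(\Gamma)$ be its invariant.

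\begin{corollary}\label{corollary:lie}
Let $\Gamma$ be a connected Lie group and let $n\geq1$. An asymptotic cone of $\Gamma$ is $n$-connected if and only if $\nu(\Gamma)\geq n+2$. In particular, $\nu$ is a quasi-isometry invariant of connected Lie groups.
\end{corollary}

This applies to all virtually polycyclic groups, since they are quasi-isometric to connected Lie groups.

\paragraph{Examples.} If $U$ is abelian, then $\cW_d$ consists of the sums of $d$ weights, and $\nu(G)$ is the least number of weights whose convex hull contains $0$. This is the kind of condition that Bieri and Groves \cite{bg} introduced for metabelian groups. It gives $\nu(\mathrm{Sol}_{2n+1})=n+1$.

Ordinary homology does not suffice in any dimension. Let $\fu=\mathfrak v\times\RR^j$, where $\mathfrak v$ is free $3$-step nilpotent on three generators. Let $A=\RR^{j+2}$ act diagonally on the $j+3$ generators, so that the only linear relation among their weights is that their sum is zero. The determinant gives an invariant symmetric form on $\mathfrak v$, so the sum of the first three weights lies in $\cW_2$, and one finds $\nu(G)=j+2$. Since $H_2(\mathfrak v)$ lives in bracket length $4$, the terms with $q=0$ alone would give $j+3$.

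\subsection{Organization.}
\S\ref{section:prelim} fixes notation. \S\ref{section:cosets} proves a vanishing theorem for the complex of cosets of tame subgroups in a nilpotent group over $\QQ$. This is a homological version in all degrees of Abels's theorem on the multiamalgam, in the framework of Abels and Holz \cite{ah}. \S\ref{section:currents} relates its hypothesis to $\nu(G)$. \S\ref{section:fillings} constructs Lipschitz fillings, using Cornulier and Tessera's device of working over a ring of functions and Young's use of Whitney decompositions. \S\ref{section:obstruction} constructs an essential cycle of dimension $\nu(G)-1$ in each asymptotic cone. \S\ref{section:main} assembles the proofs of Theorem \ref{theorem:main} and Corollary \ref{corollary:lie}.

\section{Preliminaries.}\label{section:prelim}

For $S\subset V$, let $\cone(S)$ be the set of nonnegative linear combinations of elements of $S$, with $\cone(\emptyset)=\{0\}$. Let $S^\circ=\{a\in A:\alpha(a)\leq0\text{ for all }\alpha\in S\}$. We write $M_N$ for the coinvariants of a group $N$ in a module $M$.

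\subsection{Graded nilpotent groups.}
A graded nilpotent group is a discrete group $N=\exp\fn$, where $\fn$ is a nilpotent Lie algebra over $\QQ$ which is graded by $V$ and has finitely many weights. We allow $\fn$ to be infinite dimensional. The main example is $U(\cP)=\exp(\fu\otimes_\RR\cP)$ for a commutative unital $\RR$-algebra $\cP$.

If $S\subset V$ is closed under addition, let $N_S=\exp\bigoplus_{\alpha\in S}\fn_\alpha$. For $a\in A$, let $\fn^a=\bigoplus_{\alpha(a)>0}\fn_\alpha$ and $N^a=\exp\fn^a$. Let $\rB(N)$ be the integral bar complex of $N$ and $\CE(\fn)$ the Chevalley--Eilenberg complex of $\fn$. The latter, and its homology $H_*(\fn)$, are taken \emph{over $\QQ$}. We will use the following facts.
\begin{itemize}
\item[(N1)] If $K\subset V$ is a convex cone containing $0$ and $a\in A$, then each element of $N_K$ is uniquely a product $g'g''$ with $g'\in N_{K\cap\{\alpha(a)\leq0\}}$ and $g''\in N_K\cap N^a$. This follows by induction along the lower central series.
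\item[(N2)] The sets $\exp\fn_\gamma$ generate $N$. If $L\subset V$ is a subspace, those with $\gamma\notin L$ generate a normal subgroup $N\la L\ra$, which is the exponential of a graded ideal.
\item[(N3)] The groups $H_i(N;\ZZ)$, $i>0$, are $\QQ$-vector spaces, and there is a quasi-isomorphism $\rB(N)\otimes\QQ\to\CE(\fn)$ which is natural in $\fn$ \cite[Theorem 5.11]{sw}. Both complexes split naturally into their degree zero and positive degree parts.
\end{itemize}

\begin{definition}
Let $\mu(\fn)$ be the infimum of $d_1+\dots+d_k$, with all $d_i\geq1$, such that there are weights $\alpha_i$ of $H_{d_i}(\fn)$ whose convex hull contains $0$.
\end{definition}

\begin{lemma}\label{lemma:caratheodory}
For $i=1,\dots,k$, where $k\geq1$, let $\alpha_i$ be a weight of $H_{d_i}(\fn)$ with $d_i\geq1$. If $\cone(\alpha_1,\dots,\alpha_k)$ is a subspace $L$, then $\mu(\fn)\leq\dim L+1+\sum(d_i-1)$.
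\end{lemma}

\begin{proof}
The cone contains $-\alpha_1$, so $0$ is in the convex hull of the $\alpha_i$. By Carath\'eodory's theorem it is in the convex hull of at most $\dim L+1$ of them.
\end{proof}

\subsection{Sheaves on $A$.}
We use sheaves to keep track of the way $N^a$ varies with $a$. For $Y\subset A$ open or closed, $\ZZ_Y$ denotes the constant sheaf on $Y$ extended by zero. For a chain complex $\cF$ of sheaves on $A$ in nonnegative degrees, define
$$h_j(\cF)=\mathbb H_c^{r-j}(A;\cF),$$
using hypercohomology with compact supports. We need only these standard properties.
\begin{itemize}
\item[(S1)] The functor $h_*$ takes short exact sequences to long exact sequences, and stalkwise quasi-isomorphisms to isomorphisms. It commutes with direct sums and with tensoring by $\QQ$-vector spaces. If $\cF$ vanishes in degrees $\leq j$, then $h_j(\cF)=0$.
\item[(S2)] If $O$ is open, convex and nonempty, then $h_*(\ZZ_O)$ is $\ZZ$ in degree $0$, compatibly with inclusions. So if each term of $\cF$ is a direct sum of sheaves $\ZZ_O$ or $\QQ_O$ of this kind, then $h_*(\cF)$ is the homology of the complex obtained by replacing each summand by $\ZZ$ or $\QQ$.
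\item[(S3)] If $T\subset V$ is finite, then $h_j(\ZZ_{T^\circ})=0$ unless $\cone(T)$ is a subspace of dimension $j$. Indeed, a closed convex cone which is not a subspace is homeomorphic to a closed half-space, and so has no compactly supported cohomology.
\end{itemize}

\section{The complex of tame cosets.}\label{section:cosets}

Let $N$ be a graded nilpotent group. Let $\Delta(N)$ be the simplicial complex with vertex set $N$ in which a finite set is a simplex when it lies in a left coset of some $N^a$. This section proves the following.

\begin{theorem}\label{theorem:acyclic}
If $n\geq0$ and $\mu(\fn)\geq n+2$, then $\tilde H_j(\Delta(N);\ZZ)=0$ for $j\leq n$.
\end{theorem}

The proof has three parts.
\begin{itemize}
\item Lemma \ref{lemma:action} shows that $H_j(\Delta(N))$ is built from modules on which only the weights in a $j$-dimensional subspace act.
\item Lemma \ref{lemma:words} solves the corresponding problem for the Lie algebra, with coefficients.
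\item \S\ref{subsection:induction} combines the two in an induction on the dimension of the subspace.
\end{itemize}

\paragraph{Notation.} Let $\rE(N)$ be the standard free resolution of $\ZZ$, with basis all tuples $\mathbf g=(g_0,\dots,g_p)$ in $N$. The set
$$O(\mathbf g)=\{a\in A:g_0^{-1}g_i\in N^a\text{ for all }i\}$$
is open and convex. The tuples with $O(\mathbf g)\neq\emptyset$ span the ordered chain complex $\rE^t(N)$ of $\Delta(N)$. Let $\cC(N)$ be the complex of sheaves $\bigoplus_{\mathbf g}\ZZ_{O(\mathbf g)}$. Its stalk at $a$ is the sum of the chain complexes of the full simplices on the cosets of $N^a$. Hence it resolves a sheaf $F_N$ with stalks $\ZZ[N/N^a]$, and $h_*(F_N)=H_*(\Delta(N))$ by (S2).

For a $V$-graded Lie algebra $\fl$, or a $V$-graded dg Lie algebra in nonnegative degrees, let $\cD(\fl)$ be the quotient of the constant sheaf $\CE(\fl)$ by the subsheaf with stalks $\CE(\fl^a)$. Put $\CE^t(\fl)=\sum_a\CE(\fl^a)$. The stalks of $\cC(N)_N$ are the complexes $\rB(N^a)$, so (N3) and (S2) give
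\begin{equation}\label{eq:coinvariants}
H_*\big((\rE(N)/\rE^t(N))_N\big)\cong h_*(\cD(\fn))\cong H_*\big(\CE(\fn)/\CE^t(\fn)\big).
\end{equation}
The complex $\rE(N)/\rE^t(N)$ consists of free $N$-modules. So if $\tilde H_j(\Delta(N))=0$ for $j<k$, then for each normal subgroup $N'$ we have
\begin{equation}\label{eq:bottom}
H_{k+1}\big((\rE(N)/\rE^t(N))_{N'}\big)=\tilde H_k(\Delta(N))_{N'}.
\end{equation}

\subsection{The action on homology.}

\begin{lemma}\label{lemma:action}
Let $T\subset V$ be finite and $j\geq0$. Let $L_1,\dots,L_s$ be the subspaces of dimension at most $j$ which have the form $\cone(S\cup T)$ for a set $S$ of weights of $\fn$. Then $h_j(F_N\otimes\ZZ_{T^\circ})$ has a filtration $0=M_0\subset\dots\subset M_s$ by $N$-submodules, with $M_s$ the whole module, such that $N\la L_i\ra$ acts trivially on $M_i/M_{i-1}$.
\end{lemma}

\begin{proof}
We first show that every class comes from the subgroups $N_{L_i}$. For $g\in N$, let $K(g)$ be the cone spanned by the weights occurring in $\log g$. By (N1), each coset $gN^a$ contains a unique element $g'$ with $a\in K(g')^\circ$, and $K(g')\subset K(g)$. Call $g'$ the reduced element of the coset.

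Each $g\in N$ gives a global section of $F_N$. Let $F'$ be the subsheaf generated by the elements of $\bigcup N_{L_i}$. List the cones $K(g)$ which lie in no $L_i$, in an order compatible with inclusion. For each such $K$ in turn, adjoin to $F'$ the sections $g$ with $K(g)=K$. At a point $a\notin K^\circ$ this adds nothing, since $K(g')\subsetneq K$. At a point $a\in K^\circ$ these elements are reduced, so they are new basis elements of the stalk. Thus $F_N/F'$ has a finite filtration whose quotients are direct sums of sheaves $\ZZ_{K^\circ}$, where $K$ lies in no $L_i$. By (S3), $h_j(\ZZ_{K^\circ}\otimes\ZZ_{T^\circ})=0$ for these $K$. Hence
$$h_j(F'\otimes\ZZ_{T^\circ})\to h_j(F_N\otimes\ZZ_{T^\circ})$$
is onto.

The sheaf $\ZZ_{T^\circ}$ is resolved by $\bigotimes_{\beta\in T}(\ZZ_{\{\beta>0\}}\to\ZZ_A)$. By (S2), $h_*(F_N\otimes\ZZ_{T^\circ})$ is the homology of a complex $E$ whose basis consists of the pairs $(\mathbf g,T')$ such that $T'\subset T$ and some $a\in O(\mathbf g)$ is positive on $T'$. Let $E_i$ be spanned by the pairs with $\mathbf g$ in $N_{L_i}$. The part of $\cC(N)$ spanned by tuples lying in some $N_{L_i}$ resolves $F'$. Indeed, if $N_{L_i}$ meets a coset of $N^a$ then it contains the reduced element, so each coset contributes a simplicial cone or nothing. It follows that every class in $H_j(E)$ is represented in $E_1+\dots+E_s$. Let $M_i$ be the image of $H_j(E_1+\dots+E_i)$ in $H_j(E)$.

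Now let $x\in\exp\fn_\gamma$. If $\gamma\in L_l$, then $xE_l=E_l$. Suppose that $\gamma\notin L_l$, and let $(\mathbf g,T')\in E_l$, with $a\in O(\mathbf g)$ positive on $T'$. The weights of $\log(g_m^{-1}xg_m)$ lie in $\gamma+L_l$. Add to $a$ a large vector which is annihilated by $L_l$ and on which $\gamma$ is positive. Then all the $g_m$ and $xg_m$ lie in one coset of $N^a$, and $a$ is still positive on $T'\subset L_l$. So the prism operator
$$\sigma(g_0,\dots,g_p,T')=\sum_m(-1)^m(g_0,\dots,g_m,xg_m,\dots,xg_p,T')$$
maps $E_l$ into $E$, and satisfies $\partial\sigma+\sigma\partial=x-1$ there.

Write $E_1+\dots+E_i=E'+E''$, where $E'$ collects the $E_l$ with $\gamma\notin L_l$ and $E''$ collects the others. Checking on basis elements gives $\sigma(E'\cap E'')\subset E''$. If $z=z'+z''$ is a cycle with $z'\in E'$ and $z''\in E''$, then $\partial z'\in E'\cap E''$, and
$$(x-1)z-\partial\sigma z'=\sigma\partial z'+(x-1)z''\in E''.$$
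Therefore $(x-1)M_i\subset M_i$, and $(x-1)M_i\subset M_{i-1}$ if $\gamma\notin L_i$. The lemma follows from (N2).
\end{proof}

\subsection{The Lie algebra.}

A word for $\fn$ is a nonempty sequence $w=(\beta_1,d_1)\dots(\beta_l,d_l)$, where $d_i\geq1$ and $\beta_i$ is a weight of $H_{d_i}(\fn)$. We put
$$|w|=\sum(d_i-1),\qquad T_w=\{\beta_i+\dots+\beta_l:1\leq i\leq l\}.$$

\begin{lemma}\label{lemma:words}
Let $F$ be a sheaf on $A$ with free abelian stalks and with an action of a group $R$. Let $\cS$ be a class of $R$-modules which contains $0$ and is closed under subquotients, extensions, and tensoring with $\QQ$-vector spaces. Suppose that $h_j(F\otimes\ZZ_{T_w^\circ})\in\cS$ whenever $w$ is a word for $\fn$ and $j+|w|\leq n$. Then $h_j(F\otimes\cD(\fn))\in\cS$ for $j\leq n+1$.
\end{lemma}

\begin{proof}
We first reduce to a free Lie algebra. Let $\fl$ be Quillen's cobar construction on $\CE(\fn)$. It is the free graded Lie algebra on $\bigoplus_{d\geq1}\CE_d(\fn)$, with $\CE_d(\fn)$ placed in degree $d-1$. Its differential is the sum of a linear part induced by that of $\CE(\fn)$ and a quadratic part. The natural map $\fl\to\fn$ is a quasi-isomorphism \cite{quillen,hinich}. It preserves weights, so $\cD(\fl)\to\cD(\fn)$ is a quasi-isomorphism too.

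Grade $\cD(\fl)$ by length, meaning the total number of free generators in a monomial. The differential does not decrease length. Let $c$ be the nilpotency class of $\fn$, and let $\cD'$ be the subcomplex of length greater than $c(n+1)$. Brackets of length greater than $c$ vanish in $\fn$, so the image of $\cD'$ in $\cD(\fn)$ is zero in degrees $\leq n+1$. By (S1), the map $h_j(F\otimes\cD')\to h_j(F\otimes\cD(\fn))$ is zero for $j\leq n+1$. So in this range $h_j(F\otimes\cD(\fn))$ embeds in $h_j(F\otimes(\cD(\fl)/\cD'))$.

The length filtration of $\cD(\fl)/\cD'$ is finite, and the quadratic part of the differential of $\fl$ vanishes on its quotients. Let $\ff$ be the free graded Lie algebra on $\bigoplus_{d\geq1}H_d(\fn)$, with the same shift of degrees and zero differential. Choosing homogeneous representing cycles, we see that each quotient is quasi-isomorphic to the part of $\cD(\ff)$ of one length. It therefore suffices to treat that part.

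Let $\cU$ be the enveloping algebra of $\ff$, which is a tensor algebra, and let $\cT$ be the sheaf with stalks $\cU/\cU\ff^a$. By the Poincar\'e--Birkhoff--Witt theorem, all weights $\lambda$ of $\cU/\cU\ff^a$ have $\lambda(a)\leq0$. So the left ideal $\cU\ff^a$ contains every homogeneous element whose weight is positive at $a$, and it is generated by these elements. In other words, it is spanned by the monomials having a suffix whose weight is positive at $a$. It follows that the kernel $\bar\cT$ of the augmentation $\cT\to\QQ_A$ is a direct sum of sheaves $\QQ_{T_w^\circ}$, each placed in degree $|w|$.

By Shapiro's lemma, $\CE(\ff^a)\to\CE(\ff;\cU/\cU\ff^a)$ is a quasi-isomorphism. Its composite with the augmentation is the inclusion into $\CE(\ff)$. Hence $\cD(\ff)$ is quasi-isomorphic, preserving length, to $\CE(\ff;\bar\cT)$ shifted up by one degree. In a fixed length, filter this complex by the number of factors from $\ff$. The filtration is finite. Its quotients have zero differential and are sums of sheaves $\QQ_{T_w^\circ}$ placed in degrees at least $|w|+1$. Only finitely many words of bounded length have $|w|\leq n$, so the hypothesis and (S1) finish the proof.
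\end{proof}

\begin{corollary}\label{corollary:linear}
If $\mu(\fn)\geq n+2$, then the groups in \eqref{eq:coinvariants} vanish in degrees $\leq n+1$.
\end{corollary}

\begin{proof}
Take $F=\ZZ_A$ and $\cS=\{0\}$. If $h_j(\ZZ_{T_w^\circ})\neq0$, then $\cone(T_w)$ is a subspace of dimension $j$. It contains each $\beta_i$, so it equals $\cone(\beta_1,\dots,\beta_l)$. Lemma \ref{lemma:caratheodory} then gives $j+|w|\geq n+1$.
\end{proof}

\subsection{Proof of Theorem \ref{theorem:acyclic}.}\label{subsection:induction}

Suppose that $M=\tilde H_k(\Delta(N))$ is the first nonzero reduced homology group, and that $k\leq n$. By \eqref{eq:bottom} and Corollary \ref{corollary:linear}, $M_N=0$. By Lemma \ref{lemma:action} with $T=\emptyset$, there is a subspace $L$ of dimension at most $n$ with $M_{N\la L\ra}\neq0$. Choose such an $L$ of least dimension, and put
$$N'=N\la L\ra,\qquad Q=N/N'\neq1.$$
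Let $\Pi$ be the set of weights of $H_1(\fq)$. These are weights of $H_1(\fn)$ lying in $L$. If $L'$ is their span, then $N\la L'\ra\subset N'$, so $L'=L$ by minimality. Since $\dim L+1<\mu(\fn)$, Carath\'eodory's theorem shows that $0$ is not in the convex hull of $\Pi$. Hence $L\neq0$, and some $b\in A$ is positive on $\Pi$. Put $K=\cone(\Pi)$. All weights of $\fq$ lie in $K\setminus\{0\}$, so $R=N_{K\setminus\{0\}}$ maps onto $Q$.

Call a module over a graded nilpotent group $R'$ \emph{thin} if it has a finite filtration such that each quotient is fixed by $R'\la L'\ra$ for some proper subspace $L'\subsetneq L$. Thin modules form a class $\cS$ as in Lemma \ref{lemma:words}, which contains the trivial modules. We will show that $M_{N'}$ is a thin $Q$-module. The top quotient of its filtration then contradicts the minimality of $L$.

By \eqref{eq:bottom} and (S2), there is an exact sequence
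$$H_{k+1}(N')\to M_{N'}\to h_k(\cC(N)_{N'}).$$
The first term is thin, because $N$ acts unipotently on $\CE_{k+1}(\fn')$. So it remains to show that the last term is thin.

\paragraph{The weights of $N'$.} We claim that each weight of $H_d(\fn')$ lies in $\alpha+K$ for some weight $\alpha$ of $H_e(\fn)$ with $0\leq e\leq d$. Since $\fq$ acts nilpotently on $H_d(\fn')$, it is enough to check this for the weights of $H_0(\fq;H_d(\fn'))$. By the Hochschild--Serre spectral sequence, each of these is a weight of $H_d(\fn)$ or of $\bigwedge^s\fq\otimes H_{d-s+1}(\fn')$ for some $s\geq2$. The claim follows by induction on $d$.

\paragraph{Split extensions.} Let $N'\rtimes R'$ be a graded nilpotent group such that the weights of $R'$ lie in $K\setminus\{0\}$. We claim that
\begin{equation}\label{eq:split}
h_j\big(\cC(N'\rtimes R')_{N'}\big)\text{ is a thin $R'$-module for }j\leq n.
\end{equation}
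A tuple $(y_0r_0,\dots,y_pr_p)$, with $y_i\in N'$ and $r_i\in R'$, belongs to the stalk of $\cC(N'\rtimes R')$ at $a$ exactly when all $r_0^{-1}r_i$ lie in $R'^a$ and all $r_0^{-1}y_{i-1}^{-1}y_ir_0$ lie in $N'^a$. Send it to
$$r_0\otimes[r_0^{-1}y_0^{-1}y_1r_0|\dots|r_0^{-1}y_{p-1}^{-1}y_pr_0]\in\ZZ R'\otimes_{\ZZ R'^a}\rB(N'^a),$$
where $R'^a$ acts on the bar complex by conjugation. This defines an $R'$-equivariant map of complexes of sheaves on $\cC(N'\rtimes R')_{N'}$. It is a quasi-isomorphism, because over each coset of $R'^a$ it is induced by a projection of simplicial sets whose other factor is the full simplex on that coset.

The degree zero part of the target is $F_{R'}$. Since $R'=R'^b$, the complex $\Delta(R')$ is a full simplex, and $h_*(F_{R'})$ is the trivial module $\ZZ$ in degree $0$. In positive degrees, (N3) lets us replace $\rB(N'^a)$ by $\CE(\fn'^a)$. Filter the latter by the value at $b$ of the total weight. This filtration is finite in each degree, and $R'^a$ preserves it and acts trivially on its quotients. The associated graded complex is the tensor product of $F_{R'}$ with the sheaf with stalks $\CE(\fn'^a)$, where $R'$ acts only on $F_{R'}$. The tensor product of $F_{R'}$ with the constant sheaf $\CE(\fn')$ has homology with trivial action. So it suffices to show that $h_j(F_{R'}\otimes\cD(\fn'))$ is thin for $j\leq n+1$.

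We apply Lemma \ref{lemma:words}. Let $w=(\beta_1,d_1)\dots(\beta_l,d_l)$ be a word for $\fn'$, and let $j+|w|\leq n$. By Lemma \ref{lemma:action}, $h_j(F_{R'}\otimes\ZZ_{T_w^\circ})$ has a finite filtration with quotients fixed by groups $R'\la L'\ra=R'\la L\cap L'\ra$, where $L'=\cone(S\cup T_w)$ is a subspace of dimension at most $j$ and $S\subset K$. We must rule out the case $L\subset L'$. In that case write $\beta_i\in\alpha_i+K$, with $\alpha_i$ a weight of $H_{e_i}(\fn)$ and $e_i\leq d_i$. Each $\beta_i$ lies in $L'$, so each $\alpha_i$ does too. Therefore $L'$ is the cone spanned by $\Pi$ and those $\alpha_i$ with $e_i\geq1$. Lemma \ref{lemma:caratheodory} gives $\mu(\fn)\leq j+1+|w|\leq n+1$, contrary to hypothesis. This proves \eqref{eq:split}.

\paragraph{Homology of thin modules.} If $Y$ is the exponential of a graded ideal in the Lie algebra of $R'$, and $W$ is a thin $R'$-module, then each $H_s(Y;W)$ is thin. To see this, we may assume that $Z=R'\la L'\ra$ acts trivially on $W$, where $L'\subsetneq L$. Consider the spectral sequence
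$$H_p\big(Y/(Y\cap Z);H_q(Y\cap Z)\otimes W\big)\Rightarrow H_{p+q}(Y;W).$$
By (N3), $H_q(Y\cap Z)$ has a finite filtration with torsion free quotients on which $R'$ acts trivially. Also $Z$ centralizes $Y/(Y\cap Z)$. So each term has a finite filtration with quotients fixed by $Z$, as required.

\paragraph{Resolving $N$ by split extensions.} For $i\geq0$, let $R_i$ be the fiber product of $i+1$ copies of $R$ over $Q$, and let $\tilde N_i=N\times_QR_i$. The projection $\tilde N_i\to R_i$ has kernel $N'$. It splits, because the first copy of $R$ is a subgroup of $N$. So \eqref{eq:split} applies to $\tilde N_i$.

Let $Z_i$ be the kernel of $\tilde N_i\to Q$. The group $Z_i/N'$ acts freely on the chain complex $\rE^t(\tilde N_i)_{N'}$, so there is a spectral sequence
$$H_s\big(Z_i/N';h_t(\cC(\tilde N_i)_{N'})\big)\Rightarrow h_{s+t}\big(\cC(\tilde N_i)_{Z_i}\big).$$
By the previous two paragraphs, $h_j(\cC(\tilde N_i)_{Z_i})$ is a thin $Q$-module for $j\leq n$.

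The groups $\tilde N_i$ form a simplicial group augmented over $N$. In degree $p$, the stalk of $\cC(\tilde N_i)_{Z_i}$ at $a$ has basis $Q\times(\tilde N_i^a)^p$. This set is the $(i+1)$-fold fiber power of the map $Q\times(\tilde N_0^a)^p\to Q\times(N^a)^p$. That map is onto, because a surjection of graded Lie algebras is onto in each weight. Hence the complexes $\cC(\tilde N_i)_{Z_i}$ form a $Q$-equivariant resolution of $\cC(N)_{N'}$. The resulting spectral sequence shows that $h_k(\cC(N)_{N'})$ is thin, which completes the proof. \qed

\section{Current algebras.}\label{section:currents}

We now relate $\nu(G)$ to the Lie algebras $\fu\otimes_\RR\cP$. Some care is needed, because $\nu$ is defined over $\RR$ and $\mu$ over $\QQ$. In this section a superscript indicates the ground ring.

\subsection{Bounding the weights.}

We will use the Hochschild--Serre filtration \cite{hs}. If $\fh\subset\fl$ is a subalgebra over a field and $E$ is an $\fl$-module, then counting factors outside $\fh$ filters $\CE(\fl;E)$, and the $j$-th quotient is $\CE(\fh;\bigwedge^j(\fl/\fh)\otimes E)$ shifted up by $j$.

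\begin{lemma}\label{lemma:currents}
Let $\fg$ be a $V$-graded Lie algebra over a field $\kappa$ of characteristic zero. Define $\cW_d(\fg)$ as for $\fu$, and take all homology and tensor products over $\kappa$.
\begin{itemize}
\item If $\cP\neq0$ is a commutative unital $\kappa$-algebra, and $E$ is a graded $\fg\otimes\cP$-module which restricts to the $\fg$-module $\fg^{\otimes q}$, then the weights of $H_p(\fg\otimes\cP;E)$ lie in $\cW_{p+q}(\fg)$.
\item If $\cP=\kappa\oplus\kappa^m$, where $\kappa^m$ is an ideal of square zero and $m\geq d$, then every element of $\cW_d(\fg)$ is a weight of $H_d(\fg\otimes\cP)$.
\item $\cW_d(\fg)+\cW_e(\fg)\subset\cW_{d+e}(\fg)$.
\end{itemize}
\end{lemma}

\begin{proof}
For the first item use the subalgebra $\fg$, and note that $\bigwedge^j(\fg\otimes(\cP/\kappa))$ is a summand of a sum of copies of $\fg^{\otimes j}$. For the second, $\cP$ is graded by $\ZZ^m$. The part of $\CE(\fg\otimes\cP)$ of degree $(1,\dots,1,0,\dots,0)$, with $q$ ones, is $\CE(\fg;\fg^{\otimes q})$ shifted up by $q$. The third item follows from the first two and the K\"unneth formula for $\fg\otimes(\cP\times\cP)$.
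\end{proof}

\begin{proposition}\label{proposition:mu}
For each commutative unital $\RR$-algebra $\cP$ and each $d\geq1$, the weights of $H_d^\QQ(\fu\otimes_\RR\cP)$ lie in $\cW_1\cup\dots\cup\cW_d$. In particular, $\mu(\fu\otimes_\RR\cP)\geq\nu(G)$.
\end{proposition}

\begin{proof}
Fix $\alpha\notin\cW_1\cup\dots\cup\cW_d$. In this proof, unadorned tensor products are over $\QQ$. Choose a homogeneous basis of $\fu$ and a finitely generated $\QQ$-algebra $\cO\subset\RR$ containing its structure constants. Let $\fg$ be the $\cO$-span of the basis. After inverting an element of $\cO$, we may assume that $\cO$ is smooth. We may also assume that for every homomorphism $x:\cO\to\CC$, the complex Lie algebra $\fg_x=\fg\otimes_\cO\CC$ has $\cW_e(\fg_x)=\cW_e$ for $e\leq d$, since this only requires finitely many matrices to have constant rank. By Noether normalization and smoothness, $\cO$ is a finitely generated projective module over a polynomial subring $\QQ[y_1,\dots,y_s]$.

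Let $J_q$ be the weight $\alpha$ part of $\CE^\QQ(\fg;\fg^{\otimes q})$, with the degree zero term omitted if $q=0$. It is a complex of free modules over $\cO_q=\cO^{\otimes q}$. We claim that
\begin{equation}\label{eq:J}
H_p(J_q\otimes_{\cO_q}W)=0\quad\text{for $p+q\leq d$ and every $\cO_q$-module $W$.}
\end{equation}
This implies the proposition. Indeed, if $\cP\neq0$, then $\fg$ is a $\QQ$-subalgebra of $\fu\otimes_\RR\cP=\fg\otimes_\cO\cP$. In weight $\alpha$ and positive degrees, the $q$-th quotient of the Hochschild--Serre filtration is a summand of $J_q\otimes_{\cO_q}(\cP/\cO)^{\otimes q}$ shifted up by $q$.

We prove \eqref{eq:J} by induction on $p$, for all $q$ at once. A nonnegative complex of free modules which is exact through degree $p$ is split exact through degree $p$. So it is enough to show that $H_p(J_q)=0$.

\paragraph{Passing to a finite quotient.} Put $R=\cO_q$ and $E=\fg^{\otimes q}$, and let $\tilde\fg=\fg\otimes R$, so that $J_q$ is the weight $\alpha$ part of $\CE^R(\tilde\fg;E)$, with the same omission if $q=0$. Write $y^{(i)}\in R$ for $y\in\cO$ placed in the $i$-th factor. Let $I\subset\cO\otimes R$ be the ideal generated by
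$$\prod_{i=1}^q\big(y_l\otimes1-1\otimes y_l^{(i)}\big),\qquad l=1,\dots,s.$$
These polynomials are monic in the $y_l$, so $(\cO\otimes R)/I$ is a finitely generated projective $R$-module. The action of $\tilde\fg$ on the $i$-th factor of $E$ identifies $y\otimes1$ with $1\otimes y^{(i)}$. Hence the ideal $\fk=\fg\otimes_\cO I$ of $\tilde\fg$ acts trivially on $E$. Let $\bar\fg=\tilde\fg/\fk$.

The dg Lie algebra $\fk\to\tilde\fg$, in degrees $1$ and $0$, is a resolution of $\bar\fg$ which splits over $R$. So its Chevalley--Eilenberg complex with coefficients in $E$ computes $H_*^R(\bar\fg;E)$. Filter this complex by the number $j$ of factors from the copy of $\fk$ in degree $1$. The $j$-th quotient is $\CE^R(\tilde\fg;\mathrm{Sym}_R^j\fk\otimes_RE)$ shifted up by $2j$, and $j=0$ gives a subcomplex. For $j\geq1$, the weight $\alpha$ part of the unshifted quotient is a summand of
$$J_{q+j}\otimes_{\cO_{q+j}}(I\otimes_R\dots\otimes_RI),$$
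with $j$ factors $I$, where $\cO_{q+j}$ is viewed as the $j$-th tensor power of $\cO\otimes R$ over $R$. By induction it has no homology in degree $p+1-2j$, because $p+1-2j<p$ and $(p+1-2j)+(q+j)\leq d$. Therefore $H_p(J_q)$ embeds in $H_p^R(\bar\fg;E)_\alpha$.

\paragraph{The fibers.} The complex $\CE^R(\bar\fg;E)$ consists of finitely generated projective $R$-modules. By Nakayama's lemma, it suffices to show that its fiber at each homomorphism $R\to\CC$ has no homology of weight $\alpha$ in the degrees $p'$ with $1\leq p'+q\leq d$.

The fiber of $(\cO\otimes R)/I$ is a finite product of finite dimensional local algebras $\cP_x$, with residue maps $x:\cO\to\CC$. The fiber of the complex is the tensor product over $\CC$ of the complexes $\CE^\CC(\fg\otimes_\cO\cP_x;\fg_x^{\otimes_\CC q_x})$, where $\sum q_x=q$. Filtering $\cP_x$ by powers of its maximal ideal replaces $\fg\otimes_\cO\cP_x$ by $\fg_x\otimes_\CC\mathrm{gr}\,\cP_x$, and can only enlarge the set of weights in homology. By the first and third items of Lemma \ref{lemma:currents}, the homology of the fiber in degree $p'$ has its weights in $\cW_{p'+q}$. This set does not contain $\alpha$.
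\end{proof}

\begin{corollary}\label{corollary:connected}
If $\nu(G)\geq n+2$, then $\Delta(U(\cP))$ is $n$-connected for every commutative unital $\RR$-algebra $\cP$.
\end{corollary}

\begin{proof}
By Theorem \ref{theorem:acyclic}, Proposition \ref{proposition:mu} and the Hurewicz theorem, we need only prove simple connectivity when $n\geq1$. In this case \eqref{eq:ct} holds, since $\Kill(\fu)$ is a quotient of $H_0(\fu;\fu\otimes_\RR\fu)$. Under \eqref{eq:ct}, the group $U(\cP)$ is the amalgam of its subgroups $U(\cP)^a$ along their intersections (\cite[Corollary 9.D.4]{ct}, as stated in \cite[Theorem 5.8]{cohen}). This is equivalent to simple connectivity of the nerve of the cover of $U(\cP)$ by their cosets \cite[\S2]{ah}, and that nerve is homotopy equivalent to $\Delta(U(\cP))$.
\end{proof}

\subsection{A cocycle in the critical degree.}

Let $\RR[t^\RR]$ be the group algebra of $\RR$, with basis $t^s$ for $s\in\RR$. The Lie algebra $\fu[t^\RR]=\fu\otimes_\RR\RR[t^\RR]$ is graded by $V\times\RR$. We say that a cochain has weight $(\alpha,s)$ if it vanishes on homogeneous chains of every other weight. The subcomplex $\CE^t$ is still defined using only the $V$-grading.

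\begin{proposition}\label{proposition:cocycle}
Suppose that $2\leq m=\nu(G)<\infty$. There are $\RR$-multilinear real cocycles $c_1,\dots,c_k$ on $\fu[t^\RR]$, of degrees $d_i\geq1$ and weights $(\alpha_i,s_i)$, with the following properties.
\begin{itemize}
\item $\sum d_i=m$.
\item There are $\tau_i>0$ with $\sum\tau_i\alpha_i=0$ and $\sum\tau_is_i<0$.
\item There is $z\in\CE_m^\QQ(\fu[t^\RR])$ with $\partial z\in\CE^t(\fu[t^\RR])$ and $(c_1\wedge\dots\wedge c_k)(z)\neq0$.
\end{itemize}
\end{proposition}

\begin{proof}
Choose $\alpha_i\in\cW_{d_i}$ and $\tau_i>0$ with $\sum d_i=m$ and $\sum\tau_i\alpha_i=0$. Let $\cP=\RR\oplus\RR^m$ be as in Lemma \ref{lemma:currents}. Over $\RR$, the algebra $\fu\otimes_\RR\cP$ has cycles $z_i$ and cocycles $f_i$, of degree $d_i$ and weight $\alpha_i$, with $f_i(z_i)=1$.

Consider the product $\fu\otimes_\RR\cP^{2k}$ of $2k$ copies of this algebra. Let $\bar z=z_1\wedge\dots\wedge z_k$, with $z_i$ in the $i$-th copy. Let $f$ be the product of the $f_i$ with $f_i$ on the $i$-th copy, and let $f'$ be their product with $f_i$ on the $(k+i)$-th copy. Then $\bar z$ is a cycle, $f(\bar z)\neq0$ and $f'(\bar z)=0$. Both $f$ and $f'$ vanish on $\CE^t$, since for each $a$ some $\alpha_i(a)$ is nonpositive.

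Choose a $\QQ$-linear surjection $\theta:\RR\to\QQ^m$. For $\rho\in\RR$, the formula $\phi_\rho(t^s)=e^{\rho s}(1+\theta(s))$ defines a surjection of $\RR$-algebras $\RR[t^\RR]\to\cP$. Different values of $\rho$ give comaximal kernels. Choose $\rho_i$ so that the $2k$ numbers $\rho_1,\dots,\rho_k,\rho_1+\tau_1,\dots,\rho_k+\tau_k$ are distinct. They give a surjection $\Phi:\RR[t^\RR]\to\cP^{2k}$.

\paragraph{Lifting the cycle.} Let $\Lambda_0=\RR[t^\RR]\otimes_\QQ\RR$, and map it onto $\cP^{2k}$ by $x\otimes y\mapsto y\Phi(x)$. Extend this to a simplicial resolution $\Lambda_\bullet\to\cP^{2k}$ by polynomial algebras over $\Lambda_0$. Form $\fu\otimes_\RR\Lambda_j$ using the first copy of $\RR$, and regard it as a Lie algebra over the second copy. Let $D_j$ be its complex $\CE/\CE^t$ over the second copy.

Each term of $\CE/\CE^t$ is a functor of the underlying graded vector space, and a simplicial resolution of vector spaces is a simplicial homotopy equivalence. So the $D_j$ resolve the corresponding real complex $D$ for $\fu\otimes_\RR\cP^{2k}$. Each $\Lambda_j$ has the form $\cP_j\otimes_\QQ\RR$ for an $\RR$-algebra $\cP_j$, so $D_j$ is obtained by extension of scalars from the rational complex for $\fu\otimes_\RR\cP_j$. By Proposition \ref{proposition:mu} and Corollary \ref{corollary:linear}, it has no homology below degree $m$. Hence $H_m(D_0)\to H_m(D)$ is onto.

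Lift the class of $\bar z$ and write the lift as a real linear combination of rational classes. One of them is represented by a chain $z\in\CE^\QQ_m(\fu[t^\RR])$ with $\partial z\in\CE^t$ and $\Phi^*f(z)\neq\Phi^*f'(z)$.

\paragraph{Choosing the exponents.} Let $c_{i,s}$ be the component of $\phi_{\rho_i}^*f_i$ of weight $(\alpha_i,s)$. It is a cocycle, and the corresponding component of $\phi_{\rho_i+\tau_i}^*f_i$ is $e^{\tau_is}c_{i,s}$. Thus the finite sum
$$\sum_{s_1,\dots,s_k}\big(1-e^{\sum\tau_is_i}\big)(c_{1,s_1}\wedge\dots\wedge c_{k,s_k})(z)$$
is nonzero. A nonzero term has $\sum\tau_is_i\neq0$. After applying the automorphism $t^s\mapsto t^{-s}$ if necessary, it has the required properties.
\end{proof}

\section{Lipschitz fillings.}\label{section:fillings}

From now on $G$ is standard solvable. Implied constants may depend on $G$ and $n$.

\subsection{Tame subgroups.}
A conic subset is a set $C$ of weights of $\fu$ of the form $\{\alpha:\alpha(a_1)>0,\dots,\alpha(a_l)>0\}$ with $l\geq1$. There are finitely many of them, they are closed under intersection, and they include the empty set. Put $U_C=\exp\bigoplus_{\alpha\in C}\fu_\alpha$ and $G_C=U_C\rtimes A$.

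In any standard solvable group, the distance from the identity satisfies
\begin{equation}\label{eq:length}
|ua|\asymp|a|+\log(1+\|\log u\|)
\end{equation}
up to multiplicative and additive constants (see \cite[Proposition 6.B.2]{ct} and \cite[Proposition 5.7]{cohen}). This applies to both $G$ and $G_C$. So the inclusion $G_C\to G$ is bilipschitz at large scales, and by compactness it is bilipschitz at all scales.

The next lemma is \cite[Proposition 5.2]{cohen} when $n=1$.

\begin{lemma}\label{lemma:tame}
Each $G_C$ is Lipschitz $n$-connected for every $n$.
\end{lemma}

\begin{proof}
In the coordinates $g=ua$, the norm of a tangent vector is comparable to $\|\Ad(-a)(u^{-1}du)\|+|da|$. Choose $b\in A$ positive on $C$, so that $\|\Ad(-sb)\|=O(e^{-\eta s})$ on the Lie algebra of $U_C$ for $s\geq0$ and some $\eta>0$.

Let $f=(u,a):S^k\to G_C$ be $L$-Lipschitz, with $k\geq1$, and translate it so that its image contains the identity. Then $a$ is $O(L)$-Lipschitz and $|a|=O(L)$. Hence $u$ is $O(Le^{O(L)})$-Lipschitz for a left invariant metric on $U_C$. The group law is polynomial in exponential coordinates, so the contraction $u_s=\exp((1-s)\log u)$ is also $O(Le^{O(L)})$-Lipschitz on $S^k\times[0,1]$. Let $\lambda$ be a large constant multiple of $L$. Then the three homotopies
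$$(u,\,a+s\lambda b),\qquad(u_s,\,a+\lambda b),\qquad(1,\,(1-s)(a+\lambda b))$$
are $O(L)$-Lipschitz, and together they contract $f$ to a point.
\end{proof}

\subsection{Filling simplices.}
Let $\sigma_k$ denote the standard $k$-simplex. The following lemma takes the place of filling triangles in a normal form.

\begin{lemma}\label{lemma:simplices}
Suppose that $\nu(G)\geq n+2$. For $0\leq k\leq n+1$ and $\mathbf x=(x_0,\dots,x_k)\in G^{k+1}$, there are maps $\Omega_{\mathbf x}:\sigma_k\to G$ with the following properties.
\begin{itemize}
\item $\Omega_{\mathbf x}$ sends the $i$-th vertex to $x_i$, and its restriction to each face is the map for the corresponding subtuple.
\item $\Lip(\Omega_{\mathbf x})=O(1+\diam\mathbf x)$.
\end{itemize}
\end{lemma}

\begin{proof}
We treat all tuples at once, using rings of functions as in \cite{ct,cohen}. Call a left coset of $A$ a flat. Define a simplicial complex $\Delta_k$ as follows. A vertex is a $G$-equivariant function $v:G^{k+1}\to G/A$ such that $d(x_0,v(\mathbf x))/(1+\diam\mathbf x)$ is bounded. A finite set $\tau$ of vertices is a simplex if there is a conic subset $C$ such that, for each $\mathbf x$, the flats $v(\mathbf x)$ with $v\in\tau$ lie in one left coset of $G_C$.

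Let $\cP_k$ be the algebra of all functions $f:G^k\to\RR$ with $|f(g_1,\dots,g_k)|\leq e^{c(1+\sum|g_i|)}$ for some $c$ depending on $f$. A vertex of $\Delta_k$ is determined by its values on tuples with $x_0=1$. Identifying $G/A$ with $U$ and using \eqref{eq:length}, we get $\Delta_k\cong\Delta(U(\cP_k))$. By Corollary \ref{corollary:connected}, $\Delta_k$ is $n$-connected.

Forgetting one coordinate of $\mathbf x$ gives simplicial maps $\Delta_{k-1}\to\Delta_k$, and these satisfy the same identities as the face inclusions $\sigma_{k-1}\to\sigma_k$. We choose finite triangulations $\Sigma_k$ of $\sigma_k$ and simplicial maps $\phi_k:\Sigma_k\to\Delta_k$, compatible with all these maps. For $k=0$ take the vertex $x\mapsto xA$. For $1\leq k\leq n+1$, the boundary values are prescribed by $\phi_{k-1}$, and they extend by $n$-connectedness and relative simplicial approximation.

For a simplex $\tau$ of $\Sigma_k$, let $Z(\tau,\mathbf x)$ be the smallest coset of a group $G_C$ which contains the flats $\phi_k(v)(\mathbf x)$ for $v\in\tau$. This is compatible with faces of $\sigma_k$, and $Z(\tau',\mathbf x)\subset Z(\tau,\mathbf x)$ if $\tau'\subset\tau$. We define $\Omega_{\mathbf x}$ by induction on $k$ so that it maps each $\tau$ into $Z(\tau,\mathbf x)$. For $k=0$ its value is $x_0$. For $k>0$ it is already defined on $\partial\sigma_k$. Send each interior vertex $v$ to a point of $\phi_k(v)(\mathbf x)$ closest to $x_0$. Extend over the remaining simplices $\tau$ in order of dimension, by applying Lemma \ref{lemma:tame} in the bilipschitz embedded coset $Z(\tau,\mathbf x)$. The complexes $\Sigma_k$ are finite and independent of $\mathbf x$, so the Lipschitz bound follows.
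\end{proof}

\begin{proposition}\label{proposition:sufficient}
If $n\geq0$ and $\nu(G)\geq n+2$, then $G$ is Lipschitz $n$-connected, and every asymptotic cone of $G$ is $n$-connected and Lipschitz $n$-connected.
\end{proposition}

\begin{proof}
We follow the method of \cite{young,ly}. Let $D=[0,1]^{k+1}$ with $k\leq n$, and let $f:\partial D\to G$ be $L$-Lipschitz. For $s\in[0,1]$ and $g\in G$, write $s\cdot g$ for scalar multiplication in the coordinates $\fu\times A$. If $L\leq1$, translate the image of $f$ into a fixed ball and cone it off in these coordinates.

If $L>1$, take the dyadic Whitney decomposition of $D$, stopped at scale $1/L$, and subdivide barycentrically. Each simplex is uniformly bilipschitz to a regular simplex whose diameter $\delta$ is comparable to the larger of $1/L$ and its distance from $\partial D$. Order the vertices, label each by the value of $f$ at a closest point of $\partial D$, and map each simplex by the map $\Omega$ of its labels. The labels of a simplex have diameter $O(L\delta)$, so the resulting map $\bar f:D\to G$ is $O(L)$-Lipschitz. On $\partial D$ it is at distance $O(1)$ from $f$. Hence $f(x)\big(s\cdot(f(x)^{-1}\bar f(x))\big)$ is an $O(L)$-Lipschitz homotopy from $f$ to $\bar f|_{\partial D}$, and $f$ has an $O(L)$-Lipschitz filling.

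In an asymptotic cone $X$, choose a representing sequence for each point. The ultralimits of the maps $\Omega$ give maps $\Omega_{\mathbf x}:\sigma_k\to X$, compatible with faces, with $\Lip(\Omega_{\mathbf x})=O(\diam\mathbf x)$. Given a continuous $f:\partial D\to X$, apply the construction above to the full Whitney decomposition of the interior of $D$. The result extends $f$ continuously, because $f$ is uniformly continuous. It is $O(L)$-Lipschitz if $f$ is $L$-Lipschitz.
\end{proof}

\section{An obstruction in the asymptotic cone.}\label{section:obstruction}

\paragraph{Standing assumptions.} In this section $m=\nu(G)$ is finite, and $X$ is the asymptotic cone of $G$ for an ultrafilter $\omega$ and scaling constants $\lambda_i\to\infty$. By homogeneity we take the identity as basepoint.

\subsection{Coordinates on the cone.}
We describe $X$ by means of Robinson's valued field, in the spirit of \cite{cor08}. For a real sequence $x=(x_i)$, put $v(x)=-\lim_\omega\lambda_i^{-1}\log|x_i|$. Let $\KK$ be the ring of sequences with $v>-\infty$ modulo the ideal of those with $v=+\infty$. This is a real closed field, and the valuation $v$ has convex valuation ring, so it is henselian. The sequences $t^s=(e^{-s\lambda_i})$ embed $\RR[t^\RR]$ in $\KK$, with $v(t^s)=s$.

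A maximal subfield $\mathbf k\supset\RR$ of the valuation ring maps isomorphically onto the residue field. So $\KK$ is an immediate extension of $\mathbf k(t^\RR)$. By Kaplansky's theorem on the uniqueness of maximal immediate extensions in residue characteristic zero \cite{kaplansky}, $\KK$ embeds over $\mathbf k(t^\RR)$, as a valued field, in the field $\mathbf k((t^\RR))$ of series with well-ordered support.

Let $\fn=\fu\otimes_\RR\KK$ and $N=U(\KK)$. Every point of $X$ has the form $[u,a]=(u_i\cdot\lambda_ia)$ with $u\in N$ and $a\in A$. Choose a basis $e_j$ of $\fu$ which is adapted to the lower central series and consists of vectors of weights $\gamma_j$. Let $\ell_j\geq1$ be the depth of $e_j$ in that series, and let $\ell=\max\ell_j$. On $\fu_\gamma$, the operator $e^{-\gamma(a)}\Ad(a)$ and its inverse grow polynomially in $a$. So \eqref{eq:length} shows that, if $\log(u^{-1}u')=\sum e_j\otimes x_j$, then up to multiplicative constants
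\begin{equation}\label{eq:distance}
d([u,a],[u',a'])\asymp|a-a'|+\max\big\{0,\ \max_j\big(-v(x_j)-\gamma_j(a)\big)\big\}.
\end{equation}
For $a\in A$ and $\epsilon\geq0$, define a $\QQ$-subalgebra
$$\fn(a,\epsilon)=\Big\{\sum e_j\otimes x_j:\ \gamma_j(a)+v(x_j)\geq-\epsilon\ell_j\text{ for all }j\Big\},$$
and let $N(a,\epsilon)$ be its exponential. For $u\in N$, let $X_u=\{[u,a]:a\in A\}$. We read off the following from \eqref{eq:distance}.
\begin{itemize}
\item The map $a\mapsto[u,a]$ is bilipschitz.
\item $[u,a]=[u',a']$ exactly when $a=a'$ and $u^{-1}u'\in N(a,0)$. For fixed $u$ and $u'$, the set of such $a$ is convex.
\item For each $\epsilon>0$ there is $\delta>0$ such that, if $Y\subset X$ has diameter at most $\delta$, then all $u$ for which $X_u$ meets $Y$ lie in one left coset of some $N(a,\epsilon)$.
\end{itemize}
Note also that any finite subset of $N^a$ lies in $N(sa,0)$ for large $s$.

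\subsection{An essential cycle.}
Let $\Rips_\delta(X)$ be the complex whose simplices are the finite subsets of $X$ of diameter at most $\delta$. If $f$ is a continuous map from a finite complex to $X$, then on every sufficiently fine iterated barycentric subdivision, $f$ induces a simplicial map to $\Rips_\delta(X)$.

\begin{proposition}\label{proposition:cycle}
There are a finite $(m-1)$-dimensional complex $\Sigma$, an integral $(m-1)$-cycle $\zeta$ in $\Sigma$, a continuous map $f:\Sigma\to X$ and a number $\delta>0$ such that, for every sufficiently fine iterated barycentric subdivision, the image of $\zeta$ is not a boundary in $\Rips_\delta(X)$. In particular, $H_{m-1}(X;\ZZ)\neq0$.
\end{proposition}

\begin{proof}
Take $c_i$, $d_i$, $\alpha_i$, $s_i$, $\tau_i$ and $z$ from Proposition \ref{proposition:cocycle}. Extend $c_i$ linearly over $\mathbf k$, and then term by term to $\fu\otimes_\RR\mathbf k((t^\RR))$. Given finitely many well-ordered subsets of $\RR$, there are only finitely many ways to write $s_i$ as a sum of one element from each. So this extension, and the cocycle identity for it, involve only finite sums. By restriction we obtain $\mathbf k$-valued cocycles $c_i$ on $\fn$. Let $c=c_1\wedge\dots\wedge c_k$.

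If $c_i$ does not vanish on $\fn(a,\epsilon)$, then $\alpha_i(a)+s_i\geq-\epsilon\ell d_i$. Choose $\epsilon>0$ with $\epsilon\ell\sum\tau_id_i<-\sum\tau_is_i$. Since $\sum\tau_i\alpha_i=0$, these inequalities cannot all hold at one point $a$. Therefore $c$ vanishes on every $\fn(a,\epsilon)$.

Let $\Delta^\epsilon\supset\Delta(N)$ be the complex whose simplices are the finite subsets of left cosets of the groups $N(a,\epsilon)$. By (N3), $c$ pulls back to an invariant cocycle on $\rE(N)$ which vanishes on the chains of $\Delta^\epsilon$. By Corollary \ref{corollary:connected}, $\Delta(N)$ is $(m-2)$-connected. So \eqref{eq:coinvariants} and \eqref{eq:bottom} show that the class of $z$ lifts to a chain $y\in\rE_m(N)$ whose boundary $\zeta$ lies in $\Delta(N)$, with $c(y)\neq0$. If $\zeta=\partial y'$ for a chain $y'$ of $\Delta^\epsilon$, then $y-y'$ is a boundary in $\rE(N)$ and $c(y)=c(y')=0$. Hence $\zeta$ does not bound in $\Delta^\epsilon$.

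Let $\Sigma\subset\Delta(N)$ be the subcomplex spanned by the simplices of $\zeta$. For each simplex $\tau$ of $\Sigma$, the sets $X_u$ with $u\in\tau$ have a common point. Let $f$ send the barycenter of $\tau$ to such a point. On a simplex $\tau_0\subset\dots\subset\tau_p$ of the barycentric subdivision, extend $f$ affinely in $X_u$ for some $u\in\tau_0$. By convexity, the choice of $u$ does not matter. Thus $f$ is continuous, and maps the closed barycentric star of each vertex $u$ into $X_u$.

Take $\delta$ corresponding to $\epsilon$ as above. Choosing for each $x\in X$ some $u$ with $x\in X_u$ defines a simplicial map $\psi:\Rips_\delta(X)\to\Delta^\epsilon$. Let $\Sigma'$ be a fine subdivision. Send each vertex $w$ of $\Sigma'$ to a vertex $u(w)$ of $\Sigma$ whose closed barycentric star contains $w$. This is a simplicial approximation to the identity of $\Sigma$. Since $f(w)\in X_{u(w)}$, it is contiguous to $\psi\circ f$ as a map $\Sigma'\to\Delta^\epsilon$. So $\psi$ takes the image of $\zeta$ in $\Rips_\delta(X)$ to the nonzero class of $\zeta$ in $\Delta^\epsilon$.

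Finally, if $f_*\zeta$ bounded a singular chain, then a fine subdivision of that chain would give a filling in $\Rips_\delta(X)$.
\end{proof}

\begin{corollary}\label{corollary:noEI}
$G$ does not have a Euclidean isoperimetric inequality in dimension $m-1$.
\end{corollary}

\begin{proof}
Suppose that it does. Fix a small $\eta>0$, and subdivide $\Sigma$ so that the image of each simplex under $f$ has diameter less than $\eta$. Below, $C_1,C_2,C_3$ do not depend on $\eta$ or $i$. Represent the images of the vertices by sequences in $G$. By Proposition \ref{proposition:sufficient}, $G$ is Lipschitz $(m-2)$-connected. So for $\omega$-almost all $i$, these vertex maps extend to maps $f_i:\Sigma\to G$ which are $C_1\eta\lambda_i$-Lipschitz on each simplex, with its standard metric. The integral cycle $T_i=f_{i\#}\zeta$ has mass $O(\lambda_i^{m-1})$, with a constant depending on $\eta$.

Let $S_i$ be a filling of $T_i$ of least mass, which exists by the compactness theorem \cite{ff}. Its mass is $O(\lambda_i^m)$. We recall the usual density bound. Let $x$ be in the support of $S_i$, and let $\mathrm{vol}(\rho)$ be the mass of $S_i$ in the ball of radius $\rho$ about $x$. While this ball misses $T_i$, slicing, minimality and the isoperimetric inequality give $\mathrm{vol}(\rho)=O(\mathrm{vol}'(\rho)^{m/(m-1)})$ for almost every $\rho$. Hence $\mathrm{vol}(\rho)$ is at least a constant multiple of $\rho^m$.

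It follows that $f_i(\Sigma)$ and the support of $S_i$ lie in the open $C_2\eta\lambda_i$-neighborhood $O_i$ of a finite set $\Xi_i$ whose size is bounded independently of $i$. We may assume that $\Xi_i$ contains the images of the vertices of $\Sigma$. Compactly supported integral currents compute the singular homology of the open set $O_i$, so $f_{i*}\zeta$ bounds a singular chain in $O_i$. Subdivide this chain and move its vertices to closest points of $\Xi_i$. This shows that the image of $\zeta$ bounds in $\Rips_{C_3\eta\lambda_i}(\Xi_i)$.

Discard the components of this complex that contain no image of a vertex of $\Sigma$. The remaining points are at distance $O(\lambda_i)$ from the identity. Number them. There are only finitely many possibilities for the numbered complex together with the map from $\Sigma$, so one of them occurs for $\omega$-almost all $i$. In the ultralimit, the image of $\zeta$ bounds in $\Rips_{C_3\eta}(X)$. For small $\eta$, this contradicts Proposition \ref{proposition:cycle}.
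\end{proof}

\section{Proof of the main theorem.}\label{section:main}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
Proposition \ref{proposition:sufficient} shows that (1) implies (2) and (4), and clearly (4) implies (5).

The group $G$ has finite Nagata dimension, at large scales by \cite{hp} and at small scales by homogeneity. A complete Lipschitz $n$-connected space of finite Nagata dimension has Euclidean isoperimetric inequalities in dimensions $1,\dots,n$ \cite[Corollary 1.2]{bwy}. So (2) implies (3).

If (1) fails, then $m=\nu(G)$ satisfies $1\leq m-1\leq n$. Then (5) fails by Proposition \ref{proposition:cycle}, and (3) fails by Corollary \ref{corollary:noEI}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:lie}]
By the main theorem of \cite{cor11}, we may assume that $\Gamma=U\rtimes H$ as in the introduction. The action of $H$ factors through $A=H/[H,H]$. Let $G=U\rtimes A$. Since $\Gamma/U$ is the largest nilpotent quotient of $\Gamma$, zero is not a principal weight, and $G$ is standard solvable.

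In $\Gamma$ we have $|uh|\asymp|h|_H+\log(1+\|\log u\|)$ \cite[\S4]{cor11}. Comparing with \eqref{eq:length}, we see that the homomorphism $\Gamma\to G\times H$ is a quasi-isometric embedding. Its image is the fiber product over $A$. The induced embedding of cones has as image the fiber product over $A$ of the cones of $G$ and $H$. Indeed, if $(u_ia_i)$ and $(h_i)$ have the same image in the cone of $A$, then $(u_ih_i)$ maps to both.

By Pansu's theorem \cite{pansu} (see also \cite[Appendix A]{cor11}), the cone of $H$ is the associated Carnot group, and its map to $A$ is the abelianization. In exponential coordinates this is a linear projection. Hence the cone of $\Gamma$ is homeomorphic to the product of the cone of $G$ with $\RR^{\dim[H,H]}$, and Theorem \ref{theorem:main} applies.
\end{proof}

\end{document}
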